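\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title[Spherical means and Ricci curvature]{On the spherical maximal function on manifolds with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Spherical means, Ricci curvature, cut locus, $L^p$-improving estimates, sparse domination.}
\subjclass[2020]{Primary: 42B25. Secondary: 53C21, 58J45.}

\begin{document}

\begin{abstract}
We prove a spherical maximal theorem on every complete Riemannian manifold of dimension $n\ge3$ with non-negative Ricci curvature. The maximal operator over all metric spheres, normalised by $r^{n-1}$, is of weak type $(2,2)$ and is bounded on $L^p$ for $p>2$, with constants depending only on $n$ and $p$. We also obtain sparse and weighted bounds, and a local version under any lower Ricci bound. The main step is an $L^p$-improving estimate, which comes from the energy inequality for a subsolution of the wave equation. On a fixed closed manifold of dimension $n\ge2$ we reach the sharp range $p>n/(n-1)$, with no restriction on the radii.
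\end{abstract}

\maketitle

\section{Introduction and main results}

The maximal function of the averages over Euclidean spheres is bounded on $L^p(\R^n)$ exactly when $p>n/(n-1)$. This is due to Stein \cite{St} for $n\ge3$ and to Bourgain \cite{Bo} for $n=2$; see \cite{RS} for a survey.

The theorem has been carried to Riemannian manifolds in two ways. On rank one symmetric spaces one can use spherical functions, as in El Kohen \cite{EK}, Nevo and Stein \cite{NS}, Ionescu \cite{Io} and, recently, Dakshi and Pusti \cite{DP}. On a closed manifold, Sogge and Stein \cite{SS} and Sogge \cite{So} used Fourier integral operators to treat small spheres; see also \cite{GLRS} and \cite[Section 7]{ILT}. The second method needs a smooth distance function, so the radii stay below the injectivity radius, and the constants depend on many derivatives of the metric.

The Hardy--Littlewood maximal theorem, in contrast, holds with a dimensional constant as soon as $\Ric\ge0$. It is natural to ask whether a lower Ricci bound is enough for a \emph{spherical} maximal theorem too. As far as we know, this was open for every finite $p$. We show that the answer is affirmative in all dimensions $n\ge3$.

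Let $M$ be a complete connected Riemannian manifold of dimension $n$, without boundary. For a unit vector $v\in T_xM$ let $c(v)$ be the distance to the cut point in the direction $v$, and let $\Theta(r,v)\,dr\,dv$ be the volume in polar coordinates about $x$. We consider
\begin{equation}\label{eq:def}
A_rf(x)=\frac1{r^{n-1}}\int_{\{c(v)\ge r\}}f(\exp_xrv)\,\Theta(r,v)\,dv,\qquad
\cM_Rf=\sup_{0<r\le R}A_r|f|,
\end{equation}
and write $\cM$ when the supremum is over all $r>0$. Let $S(x,r)$ be the metric sphere. For $f\ge0$ the area formula gives
$$
r^{1-n}\int_{S(x,r)}f\,d\mathcal H^{n-1}\le A_rf(x),
$$
with equality for all but countably many $r$.

\begin{thm}\label{thm:max}
Let $n\ge3$ and $\Ric\ge0$. Then $\cM$ is of weak type $(2,2)$ and is bounded on $L^p(M)$ for $2<p\le\infty$, with constants depending only on $n$ and $p$. If $\Ric\ge-(n-1)k^2$, the same holds for $\cM_R$, with constants depending also on $kR$.
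\end{thm}

If $\Ric\ge0$ and $M$ has Euclidean volume growth, one may divide by the area of the sphere instead of $r^{n-1}$. Without a hypothesis on the volume this is false; see Section \ref{sec:bound}.

The form of our sparse bound follows the work of Bagchi, Hait, Roncal and Thangavelu \cite{BHRT}. They showed, on the Heisenberg group, that Lacey's treatment \cite{La} of the Euclidean problem can be moved to a space of homogeneous type. One needs an $L^p$-improving estimate at a single scale, and the stability of that estimate under perturbation. An abstract formulation is given in \cite{CDPV}. The outcome is a sparse bound, and so it is here.

An indexed family $\mathcal S$ of balls is \emph{$\eta$-sparse} if there are pairwise disjoint sets $E_B\subset B$ with $|E_B|\ge\eta|B|$. Put
$$
\langle f\rangle_{B,p}=\Big(\frac1{|B|}\int_B|f|^p\Big)^{1/p},\qquad
\Lambda_{\mathcal S,p,q}(f,g)=\sum_{B\in\mathcal S}|B|\langle f\rangle_{B,p}\langle g\rangle_{B,q}.
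$$

\begin{thm}\label{thm:sparse}
Let $n\ge3$ and $\Ric\ge-(n-1)k^2$. Suppose that $2\le p<\infty$ and $(np)'<q<\infty$, or that $p=2$ and $q=(2n)'$. For $f\in C_c(M)$ and bounded, compactly supported $g$ there is an $\eta$-sparse family $\mathcal S$ such that
$$
\int_M|g|\,\cM_Rf\le C\Lambda_{\mathcal S,p,q}(f,g).
$$
Here $C$ and $\eta$ depend only on $n,p,q$ and $kR$. If $k=0$, one may replace $\cM_R$ by $\cM$.
\end{thm}

For $p\ge2$ this is, up to the boundary, the whole Euclidean range, since the estimate fails on $\R^n$ when $q<(np)'$, see \cite{La}. If the constant may depend on the metric, we obtain the exact range of Lebesgue exponents.

\begin{thm}\label{thm:closed}
Let $M$ be any closed Riemannian manifold of dimension $n\ge2$. Then $\cM$ is bounded on $L^p(M)$ if and only if $p>n/(n-1)$.
\end{thm}

\begin{rem}
We do not know whether the uniform bound of Theorem \ref{thm:max} holds in the strong form for $n/(n-1)<p\le2$, or whether it has an analogue for $n=2$.
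\end{rem}

\textbf{Outline of the proofs.} In \cite{BHRT} both single scale estimates come from the group Fourier transform, which we do not have. Instead we regard the dual of the linearised maximal operator as a superposition of wave fronts, issued from different points at different times. By the Laplacian comparison theorem, this superposition is the time derivative of a \emph{subsolution} of the wave equation. The derivative is non-negative, so a one-sided inequality is all that the energy method needs. The cut locus contributes with the favourable sign.

We also have no translations, and continuity in the radius fails: on real projective space $A_r1$ jumps to zero at the diameter. The continuity property of \cite{La,BHRT} is replaced by the fact that the energy is controlled on every uniformly spacelike hypersurface.

Several ideas are borrowed. The link with the wave equation is in \cite{St}. Cheeger and Yau \cite{CY} used the comparison theorem to transplant radial solutions of the heat equation. The resulting bound by $\iint g(x)g(x')/d(x,x')$ is familiar in $\R^n$ from the geometry of intersecting spheres \cite{Mi,Ob,HJ}. The absorption in Section \ref{sec:cont} is of the Kolmogorov--Seliverstov--Plessner type. The last section uses the angular decomposition of \cite{SSS} and Wolff's route \cite{Wo} from decoupling to local smoothing.

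\textbf{Structure of the paper.} Section \ref{sec:Lp} contains the energy inequality and the $L^p$-improving estimate. In Section \ref{sec:cont} we pass from one scale to all scales. Theorem \ref{thm:sparse} is proved in Section \ref{sec:sparse}, and Theorem \ref{thm:max} and its corollaries in Section \ref{sec:bound}. Section \ref{sec:closed}, on Theorem \ref{thm:closed}, can be read independently. We always take $f,g\ge0$, and $f\in C_c(M)$ unless stated otherwise.

\section{$L^p-L^q$ estimates for the spherical means}\label{sec:Lp}

In Sections \ref{sec:Lp}--\ref{sec:sparse} we assume $n\ge3$ and $\Ric\ge-(n-1)k^2$, and we rescale the metric so that $R=1$. Implicit constants depend only on $n$, $k$ and the exponents. We set
$$
m=\frac{n-1}2,\qquad \kappa=(n-1)k,\qquad q_0=\frac{2n}{2n-1}.
$$

\subsection{Comparison geometry}
We have $\Theta(r,v)/r^{2m}\to1$ as $r\to0$, and Bishop's comparison theorem \cite[Chapter III]{Ch} gives
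\begin{equation}\label{eq:bishop}
\partial_r\Theta\le\Big(\frac{2m}r+\kappa\Big)\Theta,\qquad 0<r<c(v).
\end{equation}
Consequently, for $r\le1000$,
\begin{equation}\label{eq:vol}
A_r1\lesssim1,\qquad |B(x,r)|\lesssim r^n,\qquad |B(x,2r)|\lesssim|B(x,r)|.
\end{equation}
By the second bound, the kernel $d(x,x')^{-1}\one_{\{d(x,x')<2\}}$ is uniformly in $L^{n,\infty}$ in each variable. Hence the weak Young inequality \cite[Theorem 6.36]{Fo} yields
\begin{equation}\label{eq:HLS}
\iint_{d(x,x')<2}\frac{g_1(x)g_2(x')}{d(x,x')}\,dx\,dx'\lesssim\|g_1\|_{q_0}\|g_2\|_{q_0}.
\end{equation}

By dominated convergence, $r\mapsto A_rf(x)$ is continuous from the left. So the supremum in \eqref{eq:def} may be taken over rational $r$. It therefore suffices to estimate $A_Tf(x):=A_{T(x)}f(x)$, where $T:M\to(0,1]$ is measurable and takes finitely many values. We fix such a $T$.

\subsection{A subsolution of the wave equation}
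Let $0<\delta\le\min T$. Let $H$ be a smooth non-decreasing function with $H=0$ on $(-\infty,0]$ and $H=1$ on $[\delta,\infty)$. No implicit constant will depend on $\delta$ or $T$. For $x\in M$ define the measure
$$
d\nu_x(y)=\Big(\frac{m(m-1)}{d(x,y)^{m+2}}+\frac{\kappa m}{d(x,y)^{m+1}}\Big)dy,
$$
to which we add a mass $4\pi$ at $x$ when $n=3$. By \eqref{eq:vol},
\begin{equation}\label{eq:nu}
\nu_x(B(x,\rho))\lesssim\rho^{m-1},\qquad 0<\rho\le1.
\end{equation}

\begin{lem}\label{lem:sub}
Fix $x$, write $r=d(x,y)$, and let $\Phi(y,t)=r^{-m}H(t-r)$. For every $t$ and every Lipschitz function $\zeta\ge0$,
$$
\int\big(\Phi_{tt}\,\zeta+\langle\nabla\Phi,\nabla\zeta\rangle\big)dy\le\kappa\int\Phi_t\,\zeta\,dy+\int H(t-r)\,\zeta\,d\nu_x .
$$
\end{lem}

\begin{proof}
Direct computation gives
\begin{gather*}
-\Phi_r=\Phi_t+mr^{-m-1}H(t-r)\ge0,\\
\Phi_{tt}-\Phi_{rr}-\frac{2m}r\Phi_r=m(m-1)r^{-m-2}H(t-r).
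\end{gather*}
Integrate by parts along the ray in the direction $v$. The boundary term at $c(v)$ is $\Phi_r\zeta\Theta\le0$. Using \eqref{eq:bishop} and $\Phi_r\le0$, we get
$$
\int_\eps^{c(v)}\Phi_r\,\zeta_r\,\Theta\,dr\le-(\Phi_r\zeta\Theta)\big|_{r=\eps}-\int_\eps^{c(v)}\Big(\Phi_{rr}+\Big(\frac{2m}r+\kappa\Big)\Phi_r\Big)\zeta\,\Theta\,dr.
$$
As $\eps\to0$, the first term on the right tends to $H(t)\zeta(x)$ if $m=1$, and to $0$ if $m>1$. Insert the two identities, let $\eps\to0$ and integrate in $v$. This gives the lemma, because the cut locus is a null set.
\end{proof}

Let $g\ge0$ be bounded with compact support. For $t\le0$ define
\begin{equation}\label{eq:W}
W(y,t)=\int\frac{g(x)\,H\big(T(x)+t-d(x,y)\big)}{T(x)^m\,d(x,y)^m}\,dx,\qquad u=\partial_tW\ge0.
\end{equation}
Since $m+1<n$, the map $t\mapsto W(\cdot,t)$ is smooth, with values in the Lipschitz functions supported in a fixed compact set. It vanishes for $t\le-1$. In polar coordinates,
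$$
\int u(y,0)f(y)\,dy=\int g(x)\int_0^{T(x)}H'(T(x)-r)\Big(\frac r{T(x)}\Big)^mA_rf(x)\,dr\,dx.
$$
By left continuity and \eqref{eq:vol} it follows that
\begin{equation}\label{eq:dual}
\int g\,A_Tf=\lim_{\delta\to0}\int u(y,0)f(y)\,dy,\qquad \|u(\cdot,0)\|_1\lesssim\|g\|_1.
\end{equation}

\subsection{Energy estimates}
Since $u$ is bounded, the quantity
\begin{equation}\label{eq:I}
I=\int\frac{g(x)}{T(x)^m}\int_{B(x,T(x))}\int_{-T(x)}^0u(y,t)\,dt\,d\nu_x(y)\,dx
\end{equation}
is finite.

\begin{prop}\label{prop:energy}
If $h:M\to[0,\infty)$ has Lipschitz constant at most $1/2$, then
$$
\int u(y,-h(y))^2\,dy\le4e^{2\kappa}I.
$$
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:sub} at time $T(x)+t$ and integrate against $g(x)T(x)^{-m}dx$. For Lipschitz $\zeta\ge0$ we obtain
\begin{multline}\label{eq:weak}
\int\big(u_t\zeta+\langle\nabla W,\nabla\zeta\rangle\big)dy\le\kappa\int u\zeta\,dy\\
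+\int\frac{g(x)}{T(x)^m}\int H\big(T(x)+t-d(x,y)\big)\zeta(y)\,d\nu_x(y)\,dx.
\end{multline}
Let $\beta$ be smooth and non-increasing, equal to $1$ on $(-\infty,-\eps]$ and to $0$ on $[0,\infty)$. Put
$$
\chi(y,t)=e^{-2\kappa t}\beta(t+h(y)),\qquad E=\tfrac12\big(u^2+|\nabla W|^2\big).
$$
Because $u\ge0$, we may take $\zeta=u\chi$ in \eqref{eq:weak}. We then integrate over $-1\le t\le0$. The last term contributes at most $e^{2\kappa}I$.

Note that $E=0$ at $t=-1$ and $\chi=0$ at $t=0$. So the left side becomes
$$
\iint\big(\chi E_t+u\langle\nabla W,\nabla\chi\rangle\big)=\iint\big(-\chi_tE+u\langle\nabla W,\nabla\chi\rangle\big).
$$
Here $-\chi_t=2\kappa\chi+e^{-2\kappa t}|\beta'|$ and $|\nabla\chi|\le\frac12e^{-2\kappa t}|\beta'|$, while $u|\nabla W|\le E$ and $u^2\le2E$. Hence the left side is at least
$$
\kappa\iint\chi u^2+\frac14\iint|\beta'(t+h(y))|\,u^2.
$$
The first of these terms cancels the term $\kappa\iint u\zeta$ on the right. Since $u$ is continuous, letting $\eps\to0$ finishes the proof.
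\end{proof}

\subsection{$L^p-L^q$ estimates}
For a pair of points $x,x'$ we abbreviate $d=d(x,x')$, $T=T(x)$ and $T'=T(x')$.

\begin{lem}\label{lem:kernel}
We have $I\le\iint g(x)g(x')K(x,x')\,dx\,dx'$, where $K=0$ for $d\ge T+T'$, and
\begin{align}
K&\lesssim(TT')^{-m}\,d^{-1}\min(1,T'/d)^{m+1}&&\text{in all cases},\label{eq:K1}\\
K&\lesssim T^{-1}(T')^{1-n}\,\one_{\{|d-T'|<3T\}}&&\text{if }T'>20T.\label{eq:K2}
\end{align}
\end{lem}

\begin{proof}
The innermost integral in \eqref{eq:I} equals $W(y,0)-W(y,-T)$. The difference
$$
H(T'-d(x',y))-H(T'-T-d(x',y))
$$
lies in $[0,1]$. As $\delta\le T$, it vanishes unless $T'-2T<d(x',y)<T'$. So we may take
$$
K=(TT')^{-m}\int_{B(x,T)}\frac{\one_{\{T'-2T<d(x',y)<T'\}}}{d(x',y)^{m}}\,d\nu_x(y).
$$
The statement about the support is clear, and \eqref{eq:K2} follows from \eqref{eq:nu}.

For \eqref{eq:K1} we split the integral. The region $d(x,y)<d/2$ contributes only if $d<2T'$, and then it gives $O(d^{-m}d^{m-1})=O(d^{-1})$. Elsewhere $d(x,y)\gtrsim d+d(x',y)$. Polar coordinates about $x'$ bound that part by a multiple of
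$$
\int_0^{T'}\frac{r^m\,dr}{(d+r)^{m+2}}\lesssim d^{-1}\min(1,T'/d)^{m+1}.\qedhere
$$
\end{proof}

\begin{thm}\label{thm:improving}
For $0<\rho\le1$,
$$
\Big\|\sup_{\rho/2<r\le\rho}A_rf\Big\|_{2n}\lesssim\rho^{-m}\|f\|_2.
$$
\end{thm}

\begin{proof}
If $\rho/2<T\le\rho$, then \eqref{eq:K1} and \eqref{eq:HLS} give $I\lesssim\rho^{-2m}\|g\|_{q_0}^2$. Now use Proposition \ref{prop:energy} with $h=0$, together with \eqref{eq:dual} and $q_0'=2n$.
\end{proof}

Even on $\R^n$, the exponent $2n$ cannot be increased, as one sees by testing on a thin spherical shell.

\section{A substitute for the continuity property}\label{sec:cont}

The freedom to choose $h$ lets us examine the wave at a different scale in each of many disjoint balls, with no loss in the number of scales.

\begin{lem}\label{lem:boxes}
Let $B_i=B(x_i,\rho_i)$ be balls of bounded radii such that the balls $3B_i$ are pairwise disjoint. Then
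$$
\sum_i\frac1{\rho_i}\int_{-\rho_i}^0\int_{B_i}u^2\,dy\,dt\lesssim I.
$$
\end{lem}

\begin{proof}
The function $h(y)=\sup_i\min\{\rho_i,\frac12(3\rho_i-d(x_i,y))_+\}$ is $\frac12$-Lipschitz and equals $\rho_i$ on $B_i$. Apply Proposition \ref{prop:energy} to $\theta h$, and integrate over $0\le\theta\le1$.
\end{proof}

We say that $g$ is \emph{$q$-controlled} if
\begin{equation}\label{eq:control}
\langle g\rangle_{B(x,\rho),q}\le1\qquad\text{whenever } g(x)>0\text{ and }\rho\ge T(x).
\end{equation}

\begin{prop}\label{prop:key}
If $g$ is $q_0$-controlled, then $\|u(\cdot,0)\|_2^2\lesssim\int(g+g^{q_0})$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:energy} it is enough to bound $I$. We split the double integral of Lemma \ref{lem:kernel} into three parts $I_1,I_2,I_3$.

\emph{The part $T'\le20T$, $d\ge T'$.} Here $d<21T$ on the support of $K$, so \eqref{eq:K1} gives $K\lesssim T'd^{-n-1}\one_{\{d<2\}}$. If $g(x')>0$ and $T'\le\rho\le4$, then $\int_{B(x',\rho)}g\lesssim\rho^n$ by \eqref{eq:control} and \eqref{eq:vol}. Integrating first in $x$, over dyadic annuli about $x'$, we find $I_1\lesssim\int g$.

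\emph{The part $T'\le20T$, $d<T'$.} Let $g_j=g\one_{\{2^{-j-1}<T\le2^{-j}\}}$. Consider the contribution of $g_i(x)g_j(x')$. It vanishes unless $i\le j+5$, and then, since $m\ge1$,
$$
K\lesssim2^{-|i-j|}\,2^{j(n-1)}d^{-1}.
$$
Cover $\{g_j>0\}$ by balls $B$ of radius $2^{-j}$ whose centres are $2^{-j}$-separated points of that set. The balls $2B$ have bounded overlap. By \eqref{eq:HLS}, the contribution is at most a multiple of
$$
2^{-|i-j|}\,2^{j(n-1)}\sum_B\|g_i+g_j\|^2_{L^{q_0}(2B)}.
$$
Condition \eqref{eq:control} gives $\|g\|^{q_0}_{L^{q_0}(2B)}\lesssim2^{-jn}$, and $n(2-q_0)/q_0=n-1$. So the last expression is $\lesssim2^{-|i-j|}\int(g_i^{q_0}+g_j^{q_0})$. Summing in $i$ and $j$ gives $I_2\lesssim\int g^{q_0}$.

\emph{The part $T'>20T$.} By \eqref{eq:K2} we have $I_3\lesssim\int gN$, where
$$
N(x)=\frac1T\int_{\{T'>20T,\ |d-T'|<3T\}}\frac{g(x')}{(T')^{n-1}}\,dx'.
$$
Let $B_x=B(x,10T)$. We claim that
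\begin{equation}\label{eq:N}
N(x)\lesssim\frac1{T|B_x|}\int_{-10T}^0\int_{B_x}u\,dy\,dt.
\end{equation}
Take $x'$ in the domain of integration defining $N(x)$. Let $z$ be the point at distance $5T$ from $x$ on a minimal geodesic from $x$ to $x'$. Then $B(z,T)\subset B_x$, and $|B(z,T)|\gtrsim|B_x|$ by doubling. For $y\in B(z,T)$ we have $T<T'-d(x',y)<9T$, and therefore
$$
\int_{-10T}^0H'\big(T'+t-d(x',y)\big)\,dt=1,\qquad d(x',y)^{-m}\ge(T')^{-m}.
$$
Inserting this in \eqref{eq:W} proves \eqref{eq:N}.

For $\alpha>0$ let $F_\alpha=\{g>0,\ N>\alpha\}$. By the Vitali lemma there are points $x_i\in F_\alpha$ such that the balls $3B_{x_i}$ are disjoint and the balls $15B_{x_i}$ cover $F_\alpha$. We use in turn \eqref{eq:control}, doubling, \eqref{eq:N} with the Cauchy--Schwarz inequality, and Lemma \ref{lem:boxes}:
$$
\int_{F_\alpha}g\le\sum_i|15B_{x_i}|\lesssim\sum_i|B_{x_i}|\lesssim\alpha^{-2}I.
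$$
Hence
$$
I_3\lesssim\int_0^\infty\min\big(\|g\|_1,\alpha^{-2}I\big)\,d\alpha=2\big(I\|g\|_1\big)^{1/2}.
$$

Altogether $I\lesssim\int(g+g^{q_0})+(I\|g\|_1)^{1/2}$. As $I$ is finite, the last term can be absorbed.
\end{proof}

\section{Sparse bounds for the spherical maximal function}\label{sec:sparse}

Sparse forms increase with $q$. So we may assume that either $(p,q)=(2,q_0)$, or $p>2$ and $(np)'<q\le q_0$.

\begin{lem}\label{lem:local}
Suppose that $g$ is $q$-controlled. Let $B$ be a ball such that $\int g^q\le|B|$ and $B(x,T(x))\subset B$ whenever $g(x)>0$. Then
$$
\int g\,A_Tf\lesssim|B|\langle f\rangle_{B,p}.
$$
\end{lem}

\begin{proof}
The function $u(\cdot,0)$ vanishes outside $B$. By \eqref{eq:dual} it suffices to show that $\|u(\cdot,0)\|_{p'}\lesssim|B|^{1/p'}$. For $(p,q)=(2,q_0)$ this follows from Proposition \ref{prop:key} and H\"older's inequality.

Let $p>2$. Write $g=\sum_{l\ge0}g^{(l)}$, where $g^{(0)}=g\one_{\{g\le1\}}$ and $g^{(l)}=g\one_{\{2^{l-1}<g\le2^l\}}$ for $l\ge1$. Let $u_l$ be the corresponding parts of $u(\cdot,0)$. Since $(g^{(l)})^{q_0}\le2^{l(q_0-q)}g^q$, the function $2^{-l(1-q/q_0)}g^{(l)}$ is $q_0$-controlled. The case just treated and \eqref{eq:dual} give
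$$
\|u_l\|_2\lesssim2^{l(1-q/q_0)}|B|^{1/2},\qquad\|u_l\|_1\lesssim2^{l(1-q)}|B|.
$$
By H\"older's inequality, $\|u_l\|_{p'}\lesssim2^{l(1-q/(np)')}|B|^{1/p'}$. This is summable in $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sparse}]
Choose $T$ with $\int g\,\cM_1f\le2\int g\,A_Tf$. Assume first that $g$ is not null and vanishes outside a ball of radius $1/2$. For $g(x)>0$ put
$$
g^*(x)=\sup_{\rho\ge T(x)}\langle g\rangle_{B(x,\rho),q},\qquad F_j=\{g>0,\ 2^j<g^*\le2^{j+1}\}.
$$
Only radii $\rho\le1$ matter in this supremum. For $x\in F_j$ choose $\rho_x\in[T(x),1]$ with $\langle g\rangle_{B(x,\rho_x),q}>2^j$. The Vitali lemma selects a disjoint family $\cB_j$ among these balls. It also gives a measurable partition of $F_j$ into sets $F_B$, $B\in\cB_j$, such that $B(x,T(x))\subset5B$ for $x\in F_B$.

The function $2^{-j-1}g\one_{F_B}$ satisfies the hypotheses of Lemma \ref{lem:local} with the ball $5B$. Moreover $2^j\lesssim\langle g\rangle_{5B,q}$ by doubling. Therefore
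\begin{equation}\label{eq:sum}
\int g\,A_Tf\lesssim\sum_j\sum_{B\in\cB_j}|5B|\,\langle f\rangle_{5B,p}\langle g\rangle_{5B,q}.
\end{equation}

To check sparseness, let $L$ be a large integer. Suppose that $B=B(x,\rho)\in\cB_j$ meets a ball $B'\in\cB_{j'}$ of radius $\rho'$, where $j'\ge j+L$. If $\rho'\ge\rho$, then $B'\subset B(x,3\rho')$, and doubling gives $2^{j'}\lesssim g^*(x)\le2^{j+1}$. This is impossible for large $L$. Hence $B'\subset3B$. All such balls $B'$ thus have total measure at most
$$
\sum_{j'\ge j+L}2^{-j'q}\int_{3B}g^q\lesssim2^{-Lq}|B|,
$$
and we fix $L$ so that this is at most $|B|/2$. Remove them from $B$ to obtain a set $E_B$ with $|E_B|\gtrsim|5B|$. These sets are pairwise disjoint when $j$ runs over one residue class modulo $L$. Keeping the class that contributes most to \eqref{eq:sum} gives the required family.

For general $g$, cover $M$ by balls of radius $1/2$ with $1/2$-separated centres, and decompose $g$ accordingly. By \eqref{eq:vol}, the centres can be divided into boundedly many $10$-separated classes. The sparse families belonging to one class together form a sparse family, and again we keep the class that contributes most.

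Finally, if $k=0$ the constants do not depend on $R$. We choose $R$ so large that $\int g\,\cM f\le2\int g\,\cM_Rf$.
\end{proof}

\section{Boundedness properties of the spherical maximal function}\label{sec:bound}

\begin{proof}[Proof of Theorem \ref{thm:max}]
Rescale so that $R=1$. Let $F$ be a compact subset of $\{A_Tf>\alpha\}$. The function $\one_F$ is $q_0$-controlled, so \eqref{eq:dual} and Proposition \ref{prop:key} give
$$
\alpha|F|\lesssim\|f\|_2|F|^{1/2}.
$$
This is the weak type $(2,2)$ inequality for $\cM_R$ on $C_c(M)$.

By monotone convergence the inequality extends to lower semicontinuous $f\ge0$. Every non-negative Borel function in $L^2$ has a lower semicontinuous majorant of almost the same norm, so it extends to Borel functions too. In particular, changing $f$ on a null set changes $\cM_Rf$ only on a null set. The $L^\infty$ bound is contained in \eqref{eq:vol}, and Marcinkiewicz interpolation gives the range $p>2$. If $k=0$, let $R\to\infty$.
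\end{proof}

\begin{cor}\label{cor:avg}
Let $n\ge3$ and $\Ric\ge0$, and suppose that $|B(x,r)|\ge\vartheta r^n$ for all $x$ and $r$, with $\vartheta>0$. Then for $p>2$,
$$
\Big\|\sup_{r>0}\frac1{\mathcal H^{n-1}(S(\cdot,r))}\int_{S(\cdot,r)}|f|\,d\mathcal H^{n-1}\Big\|_p\le\frac{C_{n,p}}\vartheta\|f\|_p.
$$
\end{cor}

\begin{proof}
By \eqref{eq:bishop}, the function $a(r)=r^{1-n}\int_{\{c(v)>r\}}\Theta(r,v)\,dv$ is non-increasing. Since $|B(x,r)|=\int_0^ra(\rho)\rho^{n-1}d\rho$, its limit at infinity is at least $n\vartheta$. Hence $\mathcal H^{n-1}(S(x,r))\ge n\vartheta r^{n-1}$, and Theorem \ref{thm:max} applies.
\end{proof}

The volume hypothesis cannot simply be dropped. On the flat manifold $\R\times\mathbb T^{n-1}$, let $f$ be the indicator of $[-D,D]\times\mathbb T^{n-1}$, with $D$ large. The maximal function in Corollary \ref{cor:avg} is then at least $1/2$ everywhere.

As in \cite{BFP,BHRT}, the sparse bound has weighted consequences. The Muckenhoupt and reverse H\"older classes are defined with balls.

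\begin{cor}
Let $n\ge3$ and $\Ric\ge0$. Let $(p,q)$ be as in Theorem \ref{thm:sparse}, and let $p<s<q'$. Then $\cM$ is bounded on $L^s(w)$ for every $w\in A_{s/p}\cap\operatorname{RH}_{(q'/s)'}$.
\end{cor}

\begin{proof}
Let $M_{\mathrm{HL}}$ be the uncentred Hardy--Littlewood operator of the doubling space $M$. Sparseness gives
$$
\Lambda_{\mathcal S,p,q}(f,g)\lesssim\int(M_{\mathrm{HL}}f^p)^{1/p}(M_{\mathrm{HL}}g^q)^{1/q}.
$$
The hypotheses imply $w^{1-s'}\in A_{s'/q}$. By H\"older's inequality and Muckenhoupt's theorem, the integral is at most $C\|f\|_{L^s(w)}\|g\|_{L^{s'}(w^{1-s'})}$. The result follows by duality.
\end{proof}

\section{The full range on closed manifolds}\label{sec:closed}

We now prove Theorem \ref{thm:closed}, so $n\ge2$ and constants may depend on $M$. Necessity follows from Stein's example. The function equal to $d(x_0,y)^{1-n}/|\log d(x_0,y)|$ near $x_0$, and to zero elsewhere, lies in $L^{n/(n-1)}$. Its integral over every small sphere through $x_0$ is infinite.

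Fix $n/(n-1)<p<\infty$. For some $r_0>0$ the operator $\cM_{r_0}$ is bounded on $L^p(M)$, by \cite{SS} when $n\ge3$ and by \cite{So} when $n=2$; see also \cite{SoB}. It remains to treat $r_0\le r\le D$, where $D$ is the diameter.

\subsection{Decomposition near conjugate points}
Let $\phi_r$ be the geodesic flow on $SM$. For $z=(x,v)$ and $r_0/2\le r\le D+1$, put $y(z,r)=\exp_xrv$. Let $\ell(z,r)$ be the least singular value of the Jacobi matrix $J(r)=\partial_vy$. Then $\ell$ is Lipschitz and $\Theta\lesssim\ell$.

The reversal $\iota(z,r)=(-\phi_rz,r)$ preserves the measure $dz\,dr$ and exchanges $x$ and $y$. It transposes $J$, and so it preserves $\ell$.

\begin{lem}\label{lem:conj}
Uniformly in $z$, we have $|\{r:\ell(z,r)\le\mu\}|\lesssim\mu$.
\end{lem}

\begin{proof}
We work in a parallel frame. It suffices to show that, for a large constant $L$, the set cannot contain $n$ points $r_i$ with $L\mu\le|r_i-r_j|\le1/L$ for $i\ne j$.

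Given such points, choose unit vectors $w_i$ so that the Jacobi fields $Y_i=Jw_i$ satisfy $|Y_i(r_i)|\le\mu$. Since $\mu\le L^{-2}$, we have $|Y_i'(r_i)|\approx1$. The Wronskian identity $\langle Y_i',Y_j\rangle=\langle Y_i,Y_j'\rangle$ gives $\langle Y_i'(r_i),Y_j(r_i)\rangle=O(\mu)$. Also
$$
Y_j(r_i)=(r_i-r_j)Y_j'(r_j)+O(\mu+|r_i-r_j|^2).
$$
Hence $\langle Y_i'(r_i),Y_j'(r_j)\rangle=O(1/L)$ for $i\neq j$. For large $L$, this is impossible for $n$ vectors of length $\approx1$ in $\R^{n-1}$.
\end{proof}

For dyadic $\mu\lesssim1$ choose a smooth function $0\le a_\mu(z,r)\le1$ with derivatives of order $j$ of size $O(\mu^{-j})$. We take it equal to $1$ where $\mu\le\ell\le2\mu$ and $r_0\le r\le D$, and supported where $\mu/2\le\ell\le4\mu$ and $r_0/2<r<D+1$. Then
$$
A_rf(x)\lesssim\sum_\mu\mu\int a_\mu(z,r)f(y(z,r))\,dv,\qquad r_0\le r\le D.
$$
We expand each term in a Littlewood--Paley series in $r$, with pieces
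$$
U_tf(x)=\mu\iint a_\mu(z,r)\,\lambda\psi(\lambda(t-r))\,f(y(z,r))\,dv\,dr.
$$
Here $\lambda$ is dyadic, $\psi$ is a Schwartz function, and $\widehat\psi$ is supported in $1/2\le|\tau|\le2$.

Let $\eps>0$ be small. We begin the series at the first $\lambda=\lambda_\mu$ that exceeds a large constant and satisfies
\begin{equation}\label{eq:range}
\mu\ge\lambda^{-1/2+2\eps}.
\end{equation}
The first piece collects all lower frequencies, so for it $\widehat\psi=1$ near $0$.

Put $\cM^{\mu,\lambda}f=\sup_{r_0\le t\le D}|U_tf|$. Using $\iota$ and Lemma \ref{lem:conj} for the $L^1$ bound, we have
\begin{equation}\label{eq:ends}
\|\cM^{\mu,\lambda}\|_{1\to1}\lesssim\lambda\mu^2,\qquad\|\cM^{\mu,\lambda}\|_{\infty\to\infty}\lesssim\mu.
\end{equation}
For $\lambda=\lambda_\mu$ the norm on $L^p$ is therefore $O(\mu^{1/p'-16\eps})$, which is summable in $\mu$ if $\eps$ is small.

Each remaining $\lambda$ occurs with $O(\log\lambda)$ values of $\mu$. So it is enough to prove, for $\lambda>\lambda_\mu$, that
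\begin{equation}\label{eq:goal}
\|\cM^{\mu,\lambda}\|_{p\to p}\lesssim\lambda^{-c}\qquad\text{for some }c>0.
\end{equation}

\subsection{$L^2$ estimates}
Set $\Delta=\lambda^{1/2+\eps}/\mu$, so that $\Delta\le\lambda^{1-\eps}$.

\begin{lem}\label{lem:phase}
Let $b(z,r)$ have derivatives of order $j$ of size $O(\lambda^{j/2})$. Suppose that on its support $\ell\ge\mu/2$, and $\phi_rz$ is within $O(\lambda^{-1/2})$ of a fixed unit vector. Let $\omega_0$ be the covector dual to this vector, in a chart about its base point. If $|\tau|\approx\lambda$ and $|\xi-\tau\omega_0|\ge\Delta$, then for every $N$,
$$
\Big|\iint e^{i(\xi\cdot y(z,r)-\tau r)}\,b(z,r)\,dv\,dr\Big|\lesssim(\lambda+|\xi|)^{-N}.
$$
\end{lem}

\begin{proof}
Let $\omega$ be the covector dual to $\phi_rz$. By the Gauss lemma, the differential of the phase in $(v,r)$ is $(\xi-\tau\omega)\cdot dy$. We have $|\tau(\omega-\omega_0)|\lesssim\lambda^{1/2}$, and the least singular value of $dy$ is $\gtrsim\mu$. So the gradient has length
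$$
\gtrsim\mu|\xi-\tau\omega_0|\gtrsim(\lambda+|\xi|)^{1/2+\eps},
$$
where \eqref{eq:range} is used when $|\xi|\gg\lambda$. The higher derivatives of the phase are $O(|\xi|)$. Thus each integration by parts gains a factor $(\lambda+|\xi|)^{-\eps}$.
\end{proof}

\begin{prop}\label{prop:L2}
For $\lambda>\lambda_\mu$ and $t$ in a bounded interval,
$$
\|U_t\|_{2\to2}\lesssim\lambda^{(n-1)\eps}\mu\,(\lambda\mu^2)^{-(n-1)/2}.
$$
\end{prop}

\begin{proof}
With an error $O(\lambda^{-N})$, we may insert a smooth cutoff to $|r-t|\le\lambda^{-1/2}$. Take a smooth partition of unity on $SM$ at scale $\lambda^{-1/2}$, with separated centres $z_\alpha$, and write $U_t=\sum_\alpha U^\alpha$ accordingly. Each piece has norm $O(\mu\lambda^{-(n-1)/2})$ on $L^\infty$. By reversal the same holds on $L^1$, and hence on $L^2$.

Fix a boundedly overlapping cover of $M$ by balls $Q$ of radius $C\lambda^{-1/2}$, each with a chart. If $C$ is large, $U^\alpha f$ depends only on $f\one_{Q_\alpha}$ for one of these balls $Q_\alpha$. Let $\omega_\alpha$ be dual to $\phi_tz_\alpha$. Let $P_\alpha f$ be the Fourier projection of $f\one_{Q_\alpha}$, in the chart, onto the $\Delta$-neighbourhood of
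$$
\{\tau\omega_\alpha:\lambda/2\le|\tau|\le2\lambda\}.
$$
Expressing $\psi$ through $\widehat\psi$ and applying Lemma \ref{lem:phase}, we see that $U^\alpha-U^\alpha P_\alpha$ has norm $O(\lambda^{-N})$.

Given $Q$ and a frequency $\xi$, the conditions that $Q_\alpha=Q$ and that $\xi$ lie in this neighbourhood determine $\pm\omega_\alpha$ up to $O(\Delta/\lambda)$. As $\phi_t$ is bi-Lipschitz, they hold for $O((\lambda^\eps/\mu)^{n-1})$ indices $\alpha$. By Plancherel's theorem,
$$
\sum_\alpha\|P_\alpha f\|_2^2\lesssim(\lambda^\eps/\mu)^{n-1}\|f\|_2^2.
$$
After reversal the adjoint of $U^\alpha$ has the same form, and so there are projections $P'_\alpha$ with the same properties. Therefore
$$
|\langle U_tf,g\rangle|\lesssim\mu\lambda^{-(n-1)/2}\sum_\alpha\|P_\alpha f\|_2\|P'_\alpha g\|_2+\lambda^{-N}\|f\|_2\|g\|_2,
$$
and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

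The same bound holds for $\lambda^{-1}\partial_tU_t$. By the Sobolev inequality in $t$,
\begin{equation}\label{eq:M2}
\|\cM^{\mu,\lambda}\|_{2\to2}\lesssim\lambda^{n\eps}(\lambda\mu^2)^{1-n/2}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:closed}}
Let $n\ge3$, and choose $n/(n-1)<p_1<\min(p,2)$. Interpolating \eqref{eq:M2} with the $L^1$ bound in \eqref{eq:ends} gives the bound $\lambda^{n\eps}(\lambda\mu^2)^{1-n/p_1'}$ on $L^{p_1}$. The last exponent is negative. Now interpolate with the $L^\infty$ bound. Since $\lambda\mu^2\ge1$ and $\mu\lesssim1$, we get
$$
\|\cM^{\mu,\lambda}\|_{p\to p}\lesssim\lambda^{n\eps}(\lambda\mu^2)^{-c}\mu^{2c}=\lambda^{n\eps-c},
$$
with $c>0$ independent of $\eps$. This proves \eqref{eq:goal}.

Let $n=2$. Then \eqref{eq:M2} and \eqref{eq:ends} give the bound $\lambda^{2\eps}\mu^{1-2/p}$ on $L^p$, which suffices when $\mu\le\lambda^{-1/20}$. So assume $\mu>\lambda^{-1/20}$, in which case $\Delta\ll\lambda^{2/3}$. Put $F(x,t)=U_tf(x)$. It is negligible for $t$ outside a bounded interval, and Proposition \ref{prop:L2} gives
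$$
\|F\|_{L^2(M\times\R)}\lesssim\lambda^{\eps-1/2}\|f\|_2.
$$

Write $F=\sum_QF_Q$ using a smooth partition of unity in $x$ at scale $\lambda^{-1/2}$. Regard $F_Q$ as a function on $\R^2\times\R$ by means of normal coordinates. Split the directions $v$ smoothly into arcs of length $\lambda^{-1/2}$, and apply Lemma \ref{lem:phase} after reversal. Up to rapidly decreasing errors, an arc about $v$ contributes to $\widehat{F_Q}$ only within $\Delta$ of $\{\tau(v,1):|\tau|\approx\lambda\}$.

Cut the $\lambda^{2/3}$-neighbourhood of this light cone smoothly into $O(\lambda^{1/6})$ planks $\theta$ of angular width $\lambda^{-1/6}$. Let $F_{Q,\theta}$ be the corresponding Fourier projections of $F_Q$. Their kernels are bounded in $L^1$, and only an arc of directions of length $O(\lambda^{-1/6})$ contributes to each. Hence
$$
\|F_{Q,\theta}\|_\infty\lesssim\lambda^{-1/6}\|f\|_\infty,\qquad\sum_{Q,\theta}\|F_{Q,\theta}\|_2^2\lesssim\|F\|_2^2.
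$$
The decoupling theorem for the cone \cite[Theorem 1.2]{BD} states that
$$
\Big\|\sum_\theta F_{Q,\theta}\Big\|_6\lesssim\lambda^\eps\Big(\sum_\theta\|F_{Q,\theta}\|_6^2\Big)^{1/2}.
$$
By H\"older's inequality in $\theta$, and summing over $Q$,
\begin{align*}
\|F\|_6&\lesssim\lambda^{\eps+1/18}\Big(\sum_{Q,\theta}\|F_{Q,\theta}\|_6^6\Big)^{1/6}+\lambda^{-N}\|f\|_1\\
&\lesssim\lambda^{2\eps-1/18-1/6}\|f\|_\infty^{2/3}\|f\|_2^{1/3}.
\end{align*}
The same estimate holds for $\lambda^{-1}\partial_tF$. By the Sobolev inequality in $t$, the operator $\cM^{\mu,\lambda}$ is of restricted type $(6,6)$ with constant $O(\lambda^{2\eps-1/18})$. Interpolation with the $L^2$ and $L^\infty$ bounds gives \eqref{eq:goal} for every $2<p<\infty$, once $\eps$ is small. The theorem is proved. \qed

\end{document}
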